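\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{fact}[thm]{Fact}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Hamiltonian homeomorphisms are undistorted]{Hamiltonian homeomorphisms of surfaces of higher genus are undistorted}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group of Hamiltonian homeomorphisms of a closed oriented surface of genus at least two contains no distortion element. This removes every differentiability assumption from a theorem of Polterovich. For instance, an area-preserving homeomorphism of the disc which fixes the boundary pointwise, and is not the identity, is undistorted in every finitely generated group of such homeomorphisms that contains it.
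\end{abstract}

\maketitle

\section{Introduction}

This article studies how fast the powers of an area-preserving surface homeomorphism move away from the identity. An element $f\neq\Id$ of a group $G$ is a \emph{distortion element} if it lies in a finitely generated subgroup in which the word length of $f^n$ is $o(n)$. A non-trivial central element of the integer Heisenberg group is the basic example. Showing that $G$ has no such element is one of the main ways of restricting its subgroups. We first review what is known for surfaces.

\subsection{Results ``\`a la Polterovich''}

Throughout, $S$ is a closed connected oriented surface of genus at least two, with an area form $\omega$. The first result was obtained by symplectic methods.

\begin{thm}[Polterovich, \cite{Po}]
\label{t.Polterovich}
The group $\mathrm{Ham}(S)$ of smooth Hamiltonian diffeomorphisms of $S$ has no distortion element.
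\end{thm}

The proof takes two fixed points with different actions, and observes that the difference grows linearly under iteration, while each letter of a word contributes a bounded amount (see also \cite{GK}). J.~Franks and M.~Handel lowered the regularity by a different method, based on Thurston normal forms.

\begin{thm}[Franks, Handel, \cite{FH}]
\label{t.FH}
The group of area-preserving $C^1$ diffeomorphisms of $S$ isotopic to the identity has no distortion element.
\end{thm}

Both arguments need derivatives. A homeomorphism may twist infinitely fast around a fixed point, so that linking numbers are unbounded and the action is not defined.

\subsection{Results without derivatives}

If the area is forgotten, distortion is abundant. D.~Calegari and M.~Freedman \cite{CF} proved that the homeomorphisms of a sphere are distorted. E.~Militon \cite{Mi} obtained the same conclusion for a large class of homeomorphisms of any closed surface, including all those supported in a disc.

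In the conservative case, F.~B\'eguin, S.~Firmo, P.~Le Calvez and T.~Miernowski \cite{BFLM} considered plane homeomorphisms whose fixed points have bounded linking numbers. Using a transverse foliation, they found a fixed point around which a set of positive measure turns at non-zero speed, and deduced common fixed points for commuting maps. J.~Wang \cite{Wa1,Wa2} defined the action for Hamiltonian homeomorphisms under related boundedness conditions, and derived from it a $C^1$ version of Theorem~\ref{t.Polterovich}. Finally, the quasimorphisms of \cite{EPP,CHMSS} show that certain area-preserving homeomorphisms are undistorted, but they vanish on every element conjugate to its inverse. To our knowledge, the following question has remained open, even for maps supported in a disc.

\begin{quest}
\label{q.main}
Does Theorem~\ref{t.Polterovich} hold for Hamiltonian homeomorphisms?
\end{quest}

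We answer it positively, with no assumption on the fixed point set or on the linking numbers.

\subsection{Statement of the results}

The group $\cH$ of \emph{Hamiltonian homeomorphisms} is the closure of $\mathrm{Ham}(S)$ in $\mathrm{Homeo}(S)$. It consists of the area-preserving homeomorphisms isotopic to the identity whose mean rotation vector is zero (see \cite{Fa,Oh}). In particular it contains the area-preserving homeomorphisms supported in a closed disc.

By Moser's theorem we may assume, after rescaling, that $\omega$ is the area form of a hyperbolic metric. Call a homeomorphism \emph{$\delta$-small} if it moves every point by at most $\delta$. As $\mathrm{Ham}(S)$ is connected and dense in $\cH$, every $f\in\cH$ is a product of $\delta$-small elements of $\cH$. Let $\|f\|_\delta$ be the least number of factors in such a product.

\begin{thm}
\label{t.main}
For every $f\in\cH\setminus\{\Id\}$ there are $\delta>0$ and $c>0$ such that $\|f^n\|_\delta\geq cn$ for all $n\geq1$.
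\end{thm}

Since $\|\cdot\|_\delta$ is subadditive and finite on each generator of a finitely generated subgroup, we obtain:

\begin{coro}
\label{c.1}
The group $\cH$ has no distortion element.
\end{coro}

Embedding the closed disc in $S$ and extending maps by the identity gives:

\begin{coro}
\label{c.2}
The group of area-preserving homeomorphisms of the closed disc which fix the boundary pointwise has no distortion element.
\end{coro}

Here are two algebraic consequences.

\begin{coro}
\label{c.3}
Every nilpotent subgroup of $\cH$ is abelian. If $f\in\cH\setminus\{\Id\}$ and $|p|\neq|q|$, then $f^p$ and $f^q$ are not conjugate in $\cH$.
\end{coro}

Indeed, a non-abelian nilpotent group contains $g,h$ such that $[g,h]$ is non-trivial and commutes with both, and then $[g,h]^{n^2}=[g^n,h^n]$. For the second claim, $\lim\|f^n\|_\delta/n$ is homogeneous and invariant under conjugacy.

The proof follows Polterovich's scheme, with two changes. First, the two fixed points are the ends of a leaf of a transverse foliation. This is the idea of \cite{BFLM}: the orbits cross the leaf in one direction only, so they turn around its ends with a definite sign. Second, the action of a fixed point is replaced by Viterbo's spectral invariants of a small circle around it. Differences of invariants of this kind are known to behave well in the $C^0$ topology \cite{EPP,CHMSS}. The main new point is Lemma~\ref{l.local}: a \emph{one-sided} bound on linking numbers suffices to estimate these invariants. The foliation always provides such a bound, whereas the two-sided bound assumed in \cite{BFLM} may fail.

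\subsection{Questions and problems}

Our method has the following limits.

\smallskip
\noindent\textbf{1 -} We do not prove the full $C^0$ analogue of Theorem~\ref{t.FH}. An element of $\cH$ might still be distorted in a group whose generators have non-zero mean rotation vector; formula~\eqref{e.deck} fails for such generators.

\smallskip
\noindent\textbf{2 -} The area form of the hyperbolic plane has a bounded primitive, and we use this. We do not treat the torus or the sphere.

\smallskip
\noindent\textbf{3 -} Can $\delta$ and $c$ be bounded below in terms of the area of a disc displaced by $f$?

\subsection{Plan of the article}

Section~\ref{s.reduction} reduces Theorem~\ref{t.main} to a statement about certain substitutes for the action. Section~\ref{s.linking} collects elementary relations between linking and action. Section~\ref{s.tools} recalls two results and defines the substitutes. The statement is proved in Section~\ref{s.proof}. The appendix contains two examples.

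\section{A statement about regularized actions}
\label{s.reduction}

We identify the universal cover of $S$ with the upper half-plane $\HH$, with distance $d$ and area form $\omega=dx\wedge dy/y^2$. The primitive $\lambda_0=dx/y$ of $\omega$ has norm $1$. Let $\overline\HH=\HH\cup\RR\cup\{\infty\}$. Let $\cG$ be the group of orientation-preserving homeomorphisms of $\overline\HH$ which fix $\infty$ and preserve $\omega$, with the topology of uniform convergence on this closed disc.

Each $f\in\cH$ has a unique lift $\widetilde f$ commuting with the deck transformations. It is obtained by lifting any isotopy from the identity, and it extends by the identity to the boundary. The map $f\mapsto\widetilde f$ is a continuous homomorphism from $\cH$ to $\cG$. For $\delta$ small enough, $\widetilde f$ is $\delta$-small whenever $f$ is.

A \emph{decorated map} is a pair $\widehat g=(g,F)$, where $g\in\cG$ is a smooth diffeomorphism on $\HH$ and $dF=g^*\lambda_0-\lambda_0$. These pairs form a group for the law $(g,F)(h,F')=(gh,F\circ h+F')$. If $g\in\mathrm{Ham}(S)$, a \emph{decoration} of $g$ is a pair $(\widetilde g,F)$. It is unique up to adding a constant to $F$.

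\begin{prop}
\label{p.main}
For $s>0$, one can attach to each decorated map $\widehat g$ and each $z\in\HH$ two numbers $a^s_-(\widehat g,z)\leq a^s_+(\widehat g,z)$ with the following properties.
\begin{enumerate}
\item Adding a constant to $F$ adds the same constant to $a^s_\pm$, and
\[
a^s_+(\widehat g\widehat h,z)\leq a^s_+(\widehat g,hz)+a^s_+(\widehat h,z),\qquad
a^s_-(\widehat g\widehat h,z)\geq a^s_-(\widehat g,hz)+a^s_-(\widehat h,z).
\]
\item For every small enough $s$, there are $\delta,C>0$ such that every $\delta$-small $g\in\mathrm{Ham}(S)$ has a decoration satisfying $|a^s_\pm(\widehat g,z)|\leq C$ for all $z\in\HH$.
\item Every element of $\cH\setminus\{\Id\}$ has a conjugate $f$ in $\cH$ for which there are $z,z'\in\HH$ and $b>0$ as follows. For every small enough $s$, there are $g\in\mathrm{Ham}(S)$ arbitrarily close to $f$ such that $\widetilde g$ fixes $z$ and $z'$ and
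\[
a^s_-(\widehat g,z)-a^s_+(\widehat g,z')\geq b .
\]
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.main}, assuming Proposition~\ref{p.main}]
By subadditivity, $\|f^n\|_\delta/n$ converges to its infimum, and the limit is invariant under conjugacy. So we may assume that $f$ is as in (3). Fix $s$ for which (2) and (3) hold, and take $\delta$ and $C$ from (2).

Suppose that $f^n$ is a product of $N$ elements of $\cH$ which are $\delta/2$-small. Approximate each of them by a Hamiltonian diffeomorphism, and approximate $f$ by some $g$ given by (3). If the approximations are good enough, $g^n$ is a product of $N+1$ elements of $\mathrm{Ham}(S)$ which are $\delta$-small, the last one correcting the error. The product of their decorations given by (2) equals $\widehat g^{\,n}$ up to a constant. Hence (1), (2) and (3) give
\[
nb\leq a^s_-(\widehat g^{\,n},z)-a^s_+(\widehat g^{\,n},z')\leq a^s_+(\widehat g^{\,n},z)-a^s_-(\widehat g^{\,n},z')\leq 2C(N+1).
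\]
Thus $\lim\|f^n\|_{\delta/2}/n\geq b/2C$.
\end{proof}

\section{Linking numbers and their relation to the action}
\label{s.linking}

Let $\cA\subset\cG$ be the group of maps $x\mapsto\alpha x+\beta$ with $\alpha>0$ and $\beta\in\RR$. Its elements are isometries preserving $\lambda_0$, and we decorate them with $F=0$. Put $o=i$, and let $v_z\in\cA$ be the element sending $o$ to $z$. We write $D_e(z)$ for the closed hyperbolic disc of centre $z$ and \emph{area} $e$, and $D_e=D_e(o)$.

For $g\in\cG$, let $\Link_g$ be the continuous function on pairs of distinct points of $\HH\cup\RR$ which vanishes on pairs of real points and satisfies
\[
\Link_g(x,x')\equiv\tfrac1{2\pi}\big(\arg(gx-gx')-\arg(x-x')\big)\pmod 1 .
\]
For $g=\widetilde f$, it is the angular variation of the vector from $x'$ to $x$ along a lifted isotopy; this is the function called Enlace in \cite{BFLM}. We have $\Link_{gh}(x,x')=\Link_g(hx,hx')+\Link_h(x,x')$, and $\Link_v=0$ for $v\in\cA$.

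On $\HH\setminus\{o\}$ we use the coordinates $(\theta,u)\in\RR/\ZZ\times(0,\infty)$, where $\theta=\frac1{2\pi}\arg\frac{x-i}{x+i}$ and $x\in\partial D_u$. Then $\omega=du\wedge d\theta$. If $g\in\cG$ fixes $o$, we always lift it to the universal cover of $\overline\HH\setminus\{o\}$ in such a way that the lifts of $\infty$ are fixed. We denote by $\Delta_g$ the resulting variation of $\theta$. It is continuous on $\overline\HH\setminus\{o\}$, it depends continuously on $g$ on compact subsets of this set, and $\Delta_{gh}=\Delta_g\circ h+\Delta_h$.

\begin{fact}
\label{f.link}
Let $g\in\cG$.
\begin{enumerate}
\item[(a)] If $g$ fixes $o$, then $|\Delta_g-\Link_g(\cdot,o)|\leq1/2$.
\item[(b)] If $g$ is $\delta$-small, $\delta\leq1/100$ and $d(x,x')\geq10\delta$, then $|\Link_g(x,x')|\leq1$.
\item[(c)] If $g=\widetilde f$ and $\gamma$ is a deck transformation, then $|\Link_g(\gamma x,\gamma x')-\Link_g(x,x')|\leq1$.
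\end{enumerate}
\end{fact}

\begin{proof}
Item (a) holds because $\arg(x+i)\in(0,\pi)$. In (b), the vector $x-x'$ changes by less than half of its Euclidean length. The pairs in question form a connected set whose closure contains the real pairs, which gives the bound. For (c), write $\gamma x-\gamma x'=(x-x')/j(x)j(x')$, where $j$ is a real polynomial of degree at most one. The argument of $j$ varies by at most $\pi$ on $\HH$.
\end{proof}

Let $z\neq z'$, and let $\tau$ be the geodesic segment from $z'$ to $z$. Consider the loop made of $g\tau$, the geodesic $[gz,z]$, the reversed segment $\tau^{-1}$ and the geodesic $[z',gz']$. Let $W_g(y)$ be its winding number around $y$. This function has compact support. It is defined almost everywhere, since $g$ preserves the area.

The variation of argument of $g\tau$ seen from $gx$ equals that of $\tau$ seen from $x$, plus $\Link_g(x,z)-\Link_g(x,z')$. A geodesic arc contributes less than one turn. Hence
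\begin{equation}
\label{e.W}
\big|W_g(gx)-\Link_g(x,z)+\Link_g(x,z')\big|\leq4 .
\end{equation}

For a decorated map, the function $\Link_g(\cdot,z)$ is bounded. We define the \emph{truncated action}
\[
A_e(\widehat g,z)=F(z)-\int_{D_e(z)}\Link_g(x,z)\,\omega(x).
\]
The integral removes the contribution of the twisting near $z$.

\begin{fact}
\label{f.flux}
If $D=D_e(z)$ and $D'=D_e(z')$ are disjoint, then
\begin{multline*}
\Big|A_e(\widehat g,z)-A_e(\widehat g,z')-\int_{\HH\setminus(D\cup D')}(W_g\circ g)\,\omega\Big|\\
\leq d(z,gz)+d(z',gz')+8e+\int_D|\Link_g(\cdot,z')|\,\omega+\int_{D'}|\Link_g(\cdot,z)|\,\omega .
\end{multline*}
\end{fact}

\begin{proof}
We have $F(z)-F(z')=\int_{g\tau}\lambda_0-\int_\tau\lambda_0$. By Stokes' formula this is $\int(W_g\circ g)\,\omega$, up to the integrals of $\lambda_0$ on the two closing segments. It remains to apply \eqref{e.W} on $D$ and on $D'$.
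\end{proof}

\begin{fact}
\label{f.compact}
If $\widehat q=(q,F)$ fixes $o$, and if $q=\Id$ and $F=0$ outside $D_e$, then $F(o)=\int_{D_e}\Delta_q\,\omega$.
\end{fact}

\begin{proof}
Take $z=o$ and take $z'$ outside $D_e$ on the ray $\theta=0$. Represent $\theta$ in $[0,1)$. Then $W_q(qx)=\lfloor\theta(x)+\Delta_q(x)\rfloor=\Delta_q(x)+\theta(x)-\theta(qx)$. The last two terms have the same integral on $D_e$.
\end{proof}

\section{Two tools}
\label{s.tools}

The first tool combines the existence of maximal isotopies with the equivariant foliated version of Brouwer's translation theorem.

\begin{thm}[B\'eguin, Crovisier, Le Roux \cite{BCL}; Le Calvez \cite{LC}]
\label{t.foliation}
Let $f$ be a homeomorphism of $S$ isotopic to the identity. There are an isotopy $I=(f_t)$ from $\Id$ to $f$, a closed set $X$ fixed pointwise by every $f_t$, and an oriented topological foliation of $S\setminus X$ with the following property. The trajectory $t\mapsto f_t(x)$ of any $x\notin X$ is homotopic in $S\setminus X$, with fixed endpoints, to a path which crosses the leaves transversally from left to right.
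\end{thm}

We call such paths \emph{transverse}, and we count intersections positively from left to right.

The second tool comes from generating functions. Let $(\theta,\eta)$ be the coordinates on the cylinder $T^*(\RR/\ZZ)$, and let $O$ be the zero section. We refer to \cite{Vi,Th} and \cite[Section~2]{MVZ}.

\begin{thm}[Viterbo]
\label{t.Viterbo}
To each curve $L$ Hamiltonian isotopic to $O$, together with a primitive $\varphi$ of $\eta\,d\theta|_L$, are attached two numbers $c_-(L,\varphi)\leq c_+(L,\varphi)$ with the following properties.
\begin{enumerate}
\item[(i)] They are values of $\varphi$, and adding a constant to $\varphi$ adds this constant to them.
\item[(ii)] For a compactly supported Hamiltonian diffeomorphism $G$ and a primitive $\Phi$ of $G^*(\eta\,d\theta)-\eta\,d\theta$, put $c_\pm(G,\Phi)=c_\pm(G(O),\Phi\circ G^{-1})$. For the product $(G,\Phi)(G',\Phi')=(GG',\Phi\circ G'+\Phi')$, the function $c_+$ is subadditive and $c_-$ is superadditive.
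\item[(iii)] Let $(L_t,\varphi_t)$ be a smooth path, parametrized by functions $\theta_t,\eta_t,\varphi_t$ on the circle. Put $h_t=\partial_t\varphi_t-\eta_t\,\partial_t\theta_t$. Then the increment of $c_\pm$ along the path lies between $\int\min h_t\,dt$ and $\int\max h_t\,dt$.
\end{enumerate}
\end{thm}

Let $\widehat g=(g,F)$ fix $o$. The form $u\,d\theta$ is a smooth primitive of $\omega$ on $\HH$, so $u\,d\theta=\lambda_0+d\chi$ for some function $\chi$. The function $F^\circ=F+\chi\circ g-\chi$ is a primitive of $g^*(u\,d\theta)-u\,d\theta$, and $F^\circ(o)=F(o)$.

Given $s>0$, embed $\HH\setminus\{o\}$ in the cylinder by $\eta=u-s$, so that $\partial D_s$ becomes $O$. Then $g^*(\eta\,d\theta)-\eta\,d\theta=d(F^\circ-s\Delta_g)$, and we set
\[
\ell^s_\pm(\widehat g)=c_\pm\big(g(\partial D_s),\,(F^\circ-s\Delta_g)\circ g^{-1}\big).
\]

\begin{lem}
\label{l.ell}
On the group of decorated maps fixing $o$, the function $\ell^s_+$ is subadditive and $\ell^s_-$ is superadditive. Moreover $\ell^s_\pm(\widehat g)\to F(o)$ as $s\to0$, and for $s<s'$ we have
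\begin{equation}
\label{e.slope}
\int_s^{s'}\min_{\partial D_u}\Delta_g\,du\;\leq\;\ell^s_\pm(\widehat g)-\ell^{s'}_\pm(\widehat g)\;\leq\;\int_s^{s'}\max_{\partial D_u}\Delta_g\,du .
\end{equation}
\end{lem}

\begin{proof}
On any compact annulus around $o$, the map $g$ is an exact symplectic embedding isotopic to the inclusion. It therefore agrees there with a compactly supported Hamiltonian diffeomorphism of the cylinder. Taking large enough annuli, we deduce the first claim from (ii). The limit follows from (i), because $\Delta_g$ is bounded for smooth $g$.

For \eqref{e.slope}, apply (iii) with $s$ as the parameter. At the point $(\theta,s)$ we have $\theta_s=\theta+\Delta_g$, $\eta_s=u\circ g-s$ and $\varphi_s=F^\circ-s\Delta_g$. Since $\partial_uF^\circ=(u\circ g)\,\partial_u\Delta_g$, we find $h_s=-\Delta_g$.
\end{proof}

\section{Proof of Proposition~\ref{p.main}}
\label{s.proof}

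For a decorated map $\widehat g$ and a point $z$, the decorated map $\widehat g^{\,z}=v_{gz}^{-1}\,\widehat g\,v_z$ fixes $o$. We define
\[
a^s_\pm(\widehat g,z)=\ell^s_\pm(\widehat g^{\,z}).
\]
Note that $A_e(\widehat g,z)=A_e(\widehat g^{\,z},o)$.

\begin{proof}[Proof of assertion (1)]
We have $(\widehat g\widehat h)^z=\widehat g^{\,hz}\,\widehat h^{\,z}$, so the assertion follows from Theorem~\ref{t.Viterbo}(i) and Lemma~\ref{l.ell}.
\end{proof}

The other two assertions rest on the next lemma. In it, $f$ is only a homeomorphism, and $s$ does not depend on the quality of the approximation $g$.

\begin{lem}
\label{l.local}
Let $f\in\cG$ fix $o$, and let $m\geq0$ and $e>0$. Suppose that $\Link_f(\cdot,o)\geq-m$. Then, for every small enough $s$, there is a neighbourhood of $f$ in $\cG$ in which every decorated map fixing $o$ satisfies
\[
\ell^s_-(\widehat g)\geq A_e(\widehat g,o)-(m+8)e .
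\]
If instead $\Link_f(\cdot,o)\leq m$, the same holds with the conclusion $\ell^s_+(\widehat g)\leq A_e(\widehat g,o)+(m+8)e$.
\end{lem}

\begin{proof}
We prove the first statement. The second is obtained by reversing the direction of $\theta$ and the inequalities throughout. The idea is to write $g=kq$, where $k$ twists by a controlled amount, and $q$ is supported in $D_e$ and twists essentially in the positive direction.

\smallskip
\noindent\emph{Choice of constants.} Choose $e_0$ so small that, for some $r$,
\begin{equation}
\label{e.nested}
f(D_{e_0})\subset\mathrm{Int}\,D_r\quad\text{and}\quad f^{-1}(D_r)\subset\mathrm{Int}\,D_e .
\end{equation}
Choose $M>0$ such that $\Delta_f<M$ on $\{u\geq e_0\}$, boundary circle included. Take any $s\leq e/(M+3)$, and choose $s_0$ such that the analogue of \eqref{e.nested} holds for the pair $(s_0,s)$. If $g$ is close enough to $f$, it satisfies the same inclusions, and
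\[
\Delta_g>-m-1\ \text{ on }\{u\geq s_0\},\qquad\Delta_g<M\ \text{ on }\{u\geq e_0\}.
\]
Fix such a smooth $g$ with $g(o)=o$.

\smallskip
\noindent\emph{Cuts.} We work in the universal cover of $\overline\HH\setminus\{o\}$, where $\theta$ is real and $T$ denotes the translation $\theta\mapsto\theta+1$. We keep the same names for the lifted maps. A \emph{cut} is a lift of an embedded piecewise smooth arc joining $o$ to the boundary circle. It has a negative side, containing the points with $\theta$ near $-\infty$, and a positive side. We write $\beta\preceq\beta'$ if the negative side of $\beta$ is contained in that of $\beta'$. Embeddedness of the projection means that the closure of the negative side of $\beta$ lies in the negative side of $T\beta$.

Let $\beta,\beta'$ be cuts which meet transversally in finitely many points. Take the component of the intersection of their negative sides which contains the points with $\theta$ near $-\infty$. Let $\beta\wedge\beta'$ be its frontier, a line made of subarcs of $\beta$ and $\beta'$. The closure of this component is connected and lies in the negative sides of $T\beta$ and $T\beta'$. It therefore lies in the translate of the component by $T$, so $\beta\wedge\beta'$ is a cut. It is the greatest cut which is $\preceq\beta$ and $\preceq\beta'$. Define $\beta\vee\beta'$ in the same way with the positive sides. (These operations are classical in Brouwer theory.)

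Let $\tau_a$ be the cut $\{\theta=a\}$, and let $\alpha_a=g^{-1}(\tau_a)$. The points of $\tau_0\cap\alpha_a$ are those of $\tau_0$ where $\Delta_g=a$. Choose $P\in(m+1,m+2)$ and $Q\in(M,M+1)$ such that $-P$ and $Q$ are regular values of $\Delta_g|_{\tau_0}$, distinct from its limit at $o$. Put
\[
\tau'=\tau_0\vee\alpha_{-P},\qquad\alpha=\tau'\wedge\alpha_Q .
\]
Then $\alpha_{-P}\preceq\alpha\preceq\alpha_Q$ and $\alpha\preceq\tau'$.

The cuts $\tau_0$ and $\alpha_{-P}$ meet only in $\{u<s_0\}$, and $\alpha_{-P}$ is on the negative side of $\tau_0$ near the boundary circle. Each subarc of $\alpha_{-P}$ used in $\tau'$ is thus the preimage of a radial segment with ends in $g(D_{s_0})$. By \eqref{e.nested} for $(s_0,s)$, it lies in $\{u<s\}$. Hence $\tau'$ and $\tau_0$ coincide in $\{u\geq s\}$, and so do their sides. Likewise $\tau'$ meets $\alpha_Q$ only in $\{u<e_0\}$, and $\alpha$ coincides with $\tau_0$ on a neighbourhood of $\{u\geq e\}$.

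Round the finitely many corners of $\alpha$. This gives a smooth cut $\alpha^\circ$ with $T^{-1}\alpha\preceq\alpha^\circ\preceq T\alpha$, still equal to $\tau_0$ near $\{u\geq e\}$.

\smallskip
\noindent\emph{The factorization.} The projections of $\alpha^\circ$ and $\tau_0$ are smooth arcs ending at $o$, and they differ only inside $D_e$. Their inner parts are isotopic in $\mathrm{Int}\,D_e$ relative to the outer part, and an isotopy of an arc with a free end extends to a Hamiltonian isotopy. So there is an area-preserving diffeomorphism $q$, supported in $\mathrm{Int}\,D_e$ and fixing $o$, with $q(\alpha^\circ)=\tau_0$. Decorate $q$ by the function which vanishes outside $D_e$. Put $\widehat k=\widehat g\,\widehat q^{\,-1}=(k,F_k)$.

The cut $k(\tau_0)=g(\alpha^\circ)$ lies between $\tau_{-P-1}$ and $\tau_{Q+1}$. Since $k$ commutes with $T$, this gives
\begin{equation}
\label{e.k}
-m-4\leq\Delta_k\leq M+3 .
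\end{equation}
Next, let $x=(\theta,u)$ with $0\leq\theta<1$ and $u\geq s$. This point is not on the negative side of $\tau'$, so $Tx$ is not on the negative side of $\alpha^\circ$. Thus $\theta(qx)\geq-1$, and
\begin{equation}
\label{e.q}
\Delta_q\geq-2\quad\text{on }\{u\geq s\}.
\end{equation}

\smallskip
\noindent\emph{The estimate.} By Theorem~\ref{t.Viterbo}(i), $\ell^e_-(\widehat q)=0$. So \eqref{e.slope} and \eqref{e.q} give $\ell^s_-(\widehat q)\geq-2e$. Lemma~\ref{l.ell} and \eqref{e.k} give
\[
\ell^s_-(\widehat k)\geq F_k(o)-(M+3)s\geq F_k(o)-e .
\]
Fact~\ref{f.compact} and the relation $\Delta_g=\Delta_k\circ q+\Delta_q$ give
\[
F_k(o)=F(o)-\int_{D_e}\Delta_g\,\omega+\int_{D_e}\Delta_k\,\omega\geq A_e(\widehat g,o)-\frac e2-(m+4)e ,
\]
where we used Fact~\ref{f.link}(a) and \eqref{e.k}. We conclude with $\ell^s_-(\widehat g)\geq\ell^s_-(\widehat k)+\ell^s_-(\widehat q)$.
\end{proof}

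\begin{proof}[Proof of assertion (2)]
Take $e=1/10$, so that $D_e$ has radius less than $1/4$. Apply both statements of Lemma~\ref{l.local} to $f=\Id$, with $m=0$, and fix $s$ small enough for them. Let $g\in\mathrm{Ham}(S)$ be $\delta$-small, and write $g$ also for its lift.

For any $z$, the map underlying $\widehat g^{\,z}$ is $(v_{gz}^{-1}v_z)(v_z^{-1}gv_z)$. The first factor belongs to $\cA$ and moves $o$ by at most $\delta$, and the second is $\delta$-small. For small $\delta$, this map is therefore close to the identity in $\cG$, uniformly in $g$ and $z$. Hence
\[
|a^s_\pm(\widehat g,z)-A_e(\widehat g,z)|\leq1 .
\]
We normalize $F$ by $A_e(\widehat g,o)=0$. It remains to bound $A_e(\widehat g,z)$.

Let $R$ be the diameter of $S$, and suppose first that $1\leq d(z,z')\leq2R+1$. The function $W_g$ is supported in the $\delta$-neighbourhood of $[z',z]$. By \eqref{e.W} and Fact~\ref{f.link}(b), for small $\delta$ we have $|W_g\circ g|\leq6$ outside $D_e(z)\cup D_e(z')$. Fact~\ref{f.flux} then bounds $|A_e(\widehat g,z)-A_e(\widehat g,z')|$ by a constant depending only on $S$. Passing through a point at distance $R+1$ from $o$, we obtain a uniform bound for $A_e(\widehat g,z)$ when $d(o,z)\leq R$.

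Now let $\gamma$ be a deck transformation, and write $\gamma^*\lambda_0-\lambda_0=d\psi$. The function $\psi$ is $2$-Lipschitz. Let $(g_t)$ be the lift of a Hamiltonian isotopy from $\Id$ to $g$. Its vector field $Y_t$ satisfies $\iota_{Y_t}\omega=dH_t$ with $H_t$ invariant under $\gamma$. Up to a constant, $F=\int_0^1(\lambda_0(Y_t)+H_t)\circ g_t\,dt$. Therefore
\begin{equation}
\label{e.deck}
F(\gamma z)-F(z)=\psi(gz)-\psi(z).
\end{equation}
With Fact~\ref{f.link}(c), this gives $|A_e(\widehat g,\gamma z)-A_e(\widehat g,z)|\leq2\delta+e$. Every point has a translate within distance $R$ of $o$, so the proof is complete.
\end{proof}

We turn to assertion (3). Fix $f\in\cH\setminus\{\Id\}$, and take $I$, $X$ and the foliation from Theorem~\ref{t.foliation}. Since $f\neq\Id$, we have $X\neq S$. The next lemma is a variant of an argument in \cite{LC}; we prove it because we assume nothing about $X$.

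\begin{lem}
\label{l.proper}
No leaf is closed, and the $\alpha$-limit and $\omega$-limit sets of every leaf are contained in $X$.
\end{lem}

\begin{proof}
Every $y\notin X$ has a flow box $B$ and an open disc $V$, with $y\in V\subset B$, which have the following property. Suppose that $x$ and $f^n(x)$ lie in $V$, with $n\geq1$. Then the trajectory from $x$ to $f^n(x)$, closed up by an arc of $V$, is freely homotopic in $S\setminus X$ to a transverse loop crossing every plaque of $B$. Indeed, if $B$ and $V$ are small enough, the transverse paths arriving in $V$ and leaving $V$ can be spliced along a transversal through $B$ (see \cite{LC}).

Suppose that some leaf is closed or accumulates at a point $y\notin X$; in the first case let $y$ be any point of it. Let $(B_0,V_0)$ be such a pair for $y$. Complete $V_0$ to a countable cover of $S\setminus X$ by discs $V$ as above. For almost every $x\in V$, let $\kappa_V(x)\in H_1(S,\ZZ)$ be the class of the loop given by the first return to $V$. Call a class \emph{frequent} if some $\kappa_V$ takes this value on a set of positive area. Let $E\subset H_1(S,\RR)$ be the span of the frequent classes.

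We claim that a linear form $\xi$ which is non-negative on the frequent classes vanishes on $E$. Let $\rho(x)$ be the rotation vector of $x$, which exists almost everywhere and is zero on $X$. On the orbit of $V$, it is the quotient of the Birkhoff averages of $\kappa_V$ and of the return time. So $\xi(\rho)\geq0$ almost everywhere. Since $\int\rho\,\omega=0$, we get $\xi(\rho)=0$ almost everywhere. By Kac's formula, $\int_V\xi(\kappa_V)\,\omega$ is the integral of $\xi(\rho)$ over the orbit of $V$, hence is zero. This proves the claim.

For each $j$, the leaf contains a segment with ends in $B_0$ which runs through $B_0$ at least $j$ times (going round repeatedly if the leaf is closed). Close it up by a straight segment of $B_0$, and let $\xi_j$ be the intersection number with the resulting loop. A transverse loop can be taken polygonal in $B_0$. It then meets the closing segments a bounded number of times, and it meets the leaf positively. So $\xi_j$ is bounded below on each frequent class, and tends to $+\infty$ on the frequent classes coming from $V_0$. Thus $\|\xi_j|_E\|\to\infty$. A limit point of $\xi_j|_E/\|\xi_j|_E\|$ is a non-zero form on $E$ which is non-negative on the frequent classes. This contradicts the claim.
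\end{proof}

The following lemma is where we use the idea of \cite{BFLM}.

\begin{lem}
\label{l.two-points}
After replacing $f$ by a conjugate in $\cH$, there are fixed points $z,z'$ of $\widetilde f$, with distinct projections in $S$, and $m\geq0$ such that
\[
\Link_{\widetilde f}(\cdot,z)\geq-m,\qquad\Link_{\widetilde f}(\cdot,z')\leq m,\qquad\int_\HH W_{\widetilde f}\;\omega\in(0,+\infty].
\]
\end{lem}

By \eqref{e.W}, the first two inequalities imply that $W_{\widetilde f}$ is bounded below, so the integral makes sense.

\begin{proof}
There are uncountably many leaves, so we can choose a leaf $\phi$ of zero area. By Lemma~\ref{l.proper}, its $\omega$-limit and $\alpha$-limit sets lie in connected components $K$ and $K'$ of $X$, respectively. Let $\Omega$ be the component of $S\setminus(K\cup K')$ containing $\phi$. It is preserved by the isotopy, and $\phi$ is a properly embedded line in it. As $K\cup K'$ has at most two components, Alexander duality shows that $H_1(\Omega)$ is finitely generated. Hence every end of $\Omega$ has an annular neighbourhood.

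\smallskip
\noindent\emph{An arc homologous to the leaf.} Let $N$ be a closed annular neighbourhood of the end of $\Omega$ to which $\phi$ tends. Take $y\in\phi$ so far along that the rest of $\phi$ lies in $N$, and that $y$ is closer to $S\setminus\Omega$ than to the boundary circle of $N$. A shortest geodesic $\sigma$ from $y$ to $S\setminus\Omega$ stays in $N$ up to its endpoint $\zeta$. The set $\overline N\setminus\Omega$ is connected, lies in $K\cup K'$, and contains the $\omega$-limit set of $\phi$. So $\zeta\in K$.

Construct $y'$, $\sigma'$ and $\zeta'\in K'$ in the same way at the other end of $\phi$. Join $\sigma'$ to $\sigma$ by a piecewise geodesic path homotopic in $\Omega$ to the segment of $\phi$ from $y'$ to $y$. We obtain a piecewise geodesic path $\tau$ from $\zeta'$ to $\zeta$. Any loop of $\Omega$ can be pushed off the two annuli, so it has the same intersection number with $\tau$ as with $\phi$.

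Let $w_\tau(x)$ and $w_\phi(x)$ be the intersection numbers of the trajectory of $x$ with $\tau$ and with $\phi$. They are defined almost everywhere, and they vanish on $X$ and outside $\Omega$. By the preceding remark,
\[
w_\tau-w_\phi=\Theta\circ f-\Theta
\]
for a measurable integer-valued function $\Theta$. Transversality gives $w_\phi\geq0$, and $w_\phi>0$ on a set of positive area. We claim that
\begin{equation}
\label{e.positive}
\text{if $w_\tau$ is bounded below, then }\int_Sw_\tau\,\omega=\int_Sw_\phi\,\omega\in(0,+\infty].
\end{equation}
Indeed, the Birkhoff averages of both functions converge almost everywhere in $(-\infty,+\infty]$, and the limits have the same integrals as the functions. By Poincar\'e recurrence, $\Theta(f^nx)=\Theta(x)$ for infinitely many $n$, for almost every $x$. So the two limits coincide.

If $\zeta=\zeta'$, then $\tau$ is a loop. In that case $w_\tau$ is bounded, and its integral is zero because the mean rotation vector of $f$ vanishes. This contradicts \eqref{e.positive}. Hence $\zeta\neq\zeta'$.

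\smallskip
\noindent\emph{The one-sided bounds.} The trajectories of points near $\zeta$ stay near $\zeta$, by continuity of the isotopy. We bound from below the number of turns they make around $\zeta$. There are two cases.

Suppose first that $K\neq\{\zeta\}$. Take a round disc $D$ centred at $\zeta$, not containing $K$, and with radius smaller than the length of $\sigma$. One radius of $D$ lies in $\sigma$, so it meets $K$ only at $\zeta$. A trajectory in $D$ making at least two turns would contain a path which joins this radius to itself and makes exactly one turn. Closing it along the radius gives a loop in $D\setminus K$ winding around $\zeta$. This is impossible, since $K$ is connected, contains $\zeta$, and leaves $D$. So trajectories near $\zeta$ make fewer than two turns in either direction.

Suppose now that $K=\{\zeta\}$. Then $\zeta\notin K'$, and $\phi$ converges to $\zeta$. Take a small round disc $D$ centred at $\zeta$ and disjoint from $K'$. By the Schoenflies theorem, there is a homeomorphism $h_1$, supported in $\mathrm{Int}\,D$ and fixing $\zeta$, such that $h_1(\phi)$ is radial near $\zeta$. Since $w_\phi\geq0$, the trajectories of $h_1Ih_1^{-1}$ near $\zeta$ make at least $-1$ turns.

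The map $h_1$ need not preserve the area, so we correct it. Choose a radius of $D$ which is null for the measure $(h_1)_*\omega$. Apply the Oxtoby--Ulam theorem \cite{OU} to $D$ slit along this radius. It gives a homeomorphism $h_2$ supported in $D$, equal to the identity on the radius, such that $h=h_2h_1$ preserves $\omega$. Thus $h\in\cH$. As $h_2$ changes the lifted angle by at most one turn, the trajectories of $hIh^{-1}$ near $\zeta$ make at least $-3$ turns.

We now replace $f$, $I$, $X$ and $\phi$ by their images under $h$. This changes neither $K$, $K'$ nor $\Omega$. It does not change the intersection numbers of $\phi$ with the loops of $\Omega$ either. So \eqref{e.positive} still holds with the same path $\tau$.

At $\zeta'$ the same arguments, with a second conjugacy of disjoint support if needed, bound the number of turns from above.

\smallskip
\noindent\emph{Conclusion.} Lift $\tau$ to a path $\widetilde\tau$ from $z'$ to $z$. The lifted isotopy fixes both points. By Fact~\ref{f.link}(a), we have just bounded $\Link_{\widetilde f}(\cdot,z)$ from below near $z$. It is bounded away from $z$, by the same fact and the compactness of $\overline\HH$. The same applies to the upper bound for $\Link_{\widetilde f}(\cdot,z')$.

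Let $W'$ be the winding number function of the loop $\widetilde f(\widetilde\tau)\cdot\widetilde\tau^{-1}$. Then $W'-W_{\widetilde f}=\Theta'\circ\widetilde f^{-1}-\Theta'$, where $\Theta'$ is the winding number function of $\widetilde\tau\cdot[z,z']$. This function is bounded and compactly supported. So $W'$ is bounded below and has the same integral as $W_{\widetilde f}$.

Finally, follow the lifted isotopy. The point $\widetilde f_t(x)$ never meets $\widetilde f_t(\widetilde\tau)$ if $x\notin\widetilde\tau$. Hence $W'(\widetilde fx)$ is the intersection number of the trajectory of $x$ with $\widetilde\tau$. Summing over the lifts of a point of $S$ gives $w_\tau$, and the number of non-zero terms is bounded. Therefore $w_\tau$ is bounded below and $\int_\HH W'\omega=\int_Sw_\tau\,\omega$. We conclude by \eqref{e.positive}.
\end{proof}

\begin{proof}[Proof of assertion (3)]
Take $f$, $z$, $z'$ and $m$ from Lemma~\ref{l.two-points}. The lifted isotopy fixes $z$ and $z'$, so $\Link_{\widetilde f}(z,z')=0$. For small $e$, the discs $D=D_e(z)$ and $D'=D_e(z')$ are therefore disjoint, and $|\Link_{\widetilde f}|<1$ on $D\times\{z'\}$ and on $D'\times\{z\}$. As $e\to0$, the integral
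\[
J_e=\int_{\HH\setminus(D\cup D')}(W_{\widetilde f}\circ\widetilde f)\,\omega
\]
tends to a limit in $(0,+\infty]$. Fix $e$ so small that $2b:=J_e-(2m+26)e$ is positive.

Apply the first statement of Lemma~\ref{l.local} to $v_z^{-1}\widetilde fv_z$ and the second to $v_{z'}^{-1}\widetilde fv_{z'}$. Let $s$ be small enough for both. Approximate $f$ by $g\in\mathrm{Ham}(S)$. After a small Hamiltonian correction near the two distinct points $\zeta$ and $\zeta'$, we may assume that $\widetilde g$ fixes $z$ and $z'$. If $g$ is close enough to $f$, Lemma~\ref{l.local} and Fact~\ref{f.flux} give
\begin{align*}
a^s_-(\widehat g,z)-a^s_+(\widehat g,z')&\geq A_e(\widehat g,z)-A_e(\widehat g,z')-(2m+16)e\\
&\geq\int_{\HH\setminus(D\cup D')}(W_{\widetilde g}\circ\widetilde g)\,\omega-(2m+26)e .
\end{align*}
As $g\to f$, the integrand converges almost everywhere to $W_{\widetilde f}\circ\widetilde f$. It is supported in a fixed compact set, and it is uniformly bounded outside $D\cup D'$ by \eqref{e.W}. So the right-hand side tends to $2b$, and it exceeds $b$ when $g$ is close enough to $f$. This proves assertion (3), and with it Proposition~\ref{p.main}.
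\end{proof}

\section*{Appendix. Two examples of twist maps}

Let $e$ be so small that $D_e$ embeds in $S$. For a continuous function $\beta$ on $(0,\infty)$ which vanishes near $[e,\infty)$, let $f_\beta$ be the map $(\theta,u)\mapsto(\theta+\beta(u),u)$. We also view it as an element of $\cH$.

\subsection*{Example 1. The action is not bounded near the identity}
Let $\beta$ be smooth on $[0,\infty)$, and normalize $F$ to vanish outside $D_e$. Fact~\ref{f.compact} and \eqref{e.slope} give
\[
F(o)=\int_0^e\beta(u)\,du,\qquad\ell^s_\pm(\widehat f_\beta)=\int_s^e\beta(u)\,du .
\]
If $\beta$ is supported very near $0$, then $f_\beta$ is close to the identity, while $F(o)$ can take any value. So Proposition~\ref{p.main}(2) would be false for the ordinary action. If $\beta(u)=u^{-2}$ near $0$, then $f_\beta$ is a homeomorphism whose action at $o$ is infinite and whose fixed points have unbounded linking numbers. It still satisfies the one-sided hypothesis of Lemma~\ref{l.local}.

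\subsection*{Example 2. The scale $\delta$ must depend on $f$}
If $D_e$ has diameter at most $\delta$, every power of $f_\beta$ is $\delta$-small. Thus $\|f_\beta^n\|_\delta\leq1$ for all $n$, and no single $\delta$ works for all $f$ in Theorem~\ref{t.main}.

\end{document}
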